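\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{A Miyaoka--Yau Inequality for the Third Chern Class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32Q30, Secondary 14J60, 14G17.}
\keywords{Uniformisation, Chern classes, nef vector bundles, Higgs bundles, Frobenius}

\begin{document}

\begin{abstract}
We prove the sharp analogue of the Miyaoka--Yau inequality for the third Chern class of varieties of general type with nef cotangent bundle and of dimension at least $24$. Equality characterises ball quotients. The result follows from a Bogomolov inequality for the third Chern class of nef semistable bundles. With a weaker constant, the inequality holds in every dimension $n\geq 3$.
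\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth complex projective variety $X$ of dimension $n$ is called a \emph{ball quotient} if it is uniformised by the unit ball in $\mathbb{C}^n$. The cotangent bundle of such a variety is ample, and Hirzebruch's proportionality principle gives
\begin{equation}
c_k(\Omega_X)\cdot K_X^{n-k}=\frac{1}{(n+1)^k}\binom{n+1}{k}\cdot K_X^n,\qquad k=1,\ldots,n.
\label{eq-proportionality}
\end{equation}
For $k=2$, this value is extremal and detects ball quotients:

\begin{thm*}[Yau \cite{Yau}, see also Miyaoka \cite{Miy}]
Let $X$ be a smooth complex projective variety of dimension $n\geq 2$ with $K_X$ ample. Then
\[
c_2(\Omega_X)\cdot K_X^{n-2}\geq\frac{1}{(n+1)^2}\binom{n+1}{2}\cdot K_X^n,
\]
with equality if and only if $X$ is a ball quotient.
\end{thm*}

Greb--Kebekus--Peternell--Taji \cite{GKPT} treated singular minimal varieties of general type. Building on their work, M\"uller \cite{Mul} showed that the equalities \eqref{eq-proportionality}, taken together, characterise ball quotients when $K_X$ is only big and nef. He also obtained an inequality for $c_k$, under the assumption that \eqref{eq-proportionality} holds in all lower degrees. For $k\geq 3$, this assumption already forces the canonical model to be a quotient of the ball. One would like to know whether a higher Chern class satisfies an inequality of Miyaoka--Yau type in its own right, with no assumption on the lower ones. Our main result provides such an inequality.

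\begin{thm}\label{thm-main}
Let $X$ be a smooth complex projective variety of general type and of dimension $n\geq 24$. If $\Omega_X$ is nef, then
\[
c_3(\Omega_X)\cdot K_X^{n-3}\geq\frac{1}{(n+1)^3}\binom{n+1}{3}\cdot K_X^n,
\]
with equality if and only if $X$ is a ball quotient.
\end{thm}

The cotangent bundle is nef, for instance, if $X$ has a K\"ahler metric of non-positive bisectional curvature. This includes all smooth subvarieties of Abelian varieties and of smooth compact quotients of bounded symmetric domains. Note that the direction of our inequality is opposite to that of the conditional inequality for $c_3$ in \cite[Thm.\ 1.2]{Mul}, whose defect comes from the singularities of the canonical model.

Theorem \ref{thm-main} is a special case of a statement about Higgs bundles. Recall that a \emph{system of Hodge bundles} is a Higgs bundle $(E,\varphi)$ with a decomposition $E=\bigoplus E^i$ such that $\varphi(E^i)\subseteq E^{i-1}\otimes\Omega_X$. Every vector bundle is one, with $\varphi=0$.

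\begin{thm}\label{thm-Bogomolov}
Let $(E,\varphi)$ be a system of Hodge bundles of rank $r\geq 25$ on a smooth complex projective variety of dimension $n\geq 24$. Assume that $E$ is nef, that $L:=c_1(E)/r$ is ample, and that $(E,\varphi)$ is slope semistable with respect to $L$. Then
\[
\left(c_3(E)-\binom r3L^3\right)\cdot L^{n-3}\ \geq\ \frac{r-2}{250}\left(c_2(E)-\binom r2L^2\right)\cdot L^{n-2}\ \geq\ 0.
\]
\end{thm}

The second inequality is that of Bogomolov and Simpson \cite{Sim88}. The first one needs some restriction on $r$ or $n$: the bundle $\Omega_{\mathbb{P}^3}(2)$ is stable and globally generated, but has $c_3=0$. We do not claim that the bound $24$ is optimal. We do not know whether Theorem \ref{thm-main} holds for $3\leq n\leq 23$, nor whether its analogue holds for $c_k$ with $k\geq4$. In low dimensions we prove a weaker inequality.

\begin{thm}\label{thm-all-dimensions}
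Let $X$ be a smooth complex projective variety of general type and of dimension $n\geq3$. If $\Omega_X$ is nef, then
\[
K_X^n\leq 1600\cdot c_3(\Omega_X)\cdot K_X^{n-3}.
\]
In particular, if $n=3$, then $K_X^3\leq -1600\cdot e(X)$, where $e(X)$ is the topological Euler characteristic.
\end{thm}

For nef bundles, the Schur polynomials in the Chern classes are non-negative by Fulton--Lazarsfeld \cite{FL} and Demailly--Peternell--Schneider \cite{DPS}. By the example above, this alone gives no positive lower bound for $c_3$. Li--Zheng \cite[Conj.\ 4.1]{LZ} conjectured that $(-1)^ne(X)>0$ if $X$ is K\"ahler with non-positive bisectional and quasi-negative Ricci curvature; for $n=3$, Theorem \ref{thm-all-dimensions} is a quantitative form of this statement. Inequalities for $\ch_3$ have also been studied in connection with the conjecture of Bayer--Macr\`i--Toda \cite{BMT}. The recent general results \cite{CF, LLPZ} involve constants depending on the polarised variety. Closest to our approach is the work of Sun \cite{Sun}, who bounds the Chern characters of Frobenius semipositive semistable sheaves from above.

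Three of our tools come from earlier work. As in Langer's proof of the Miyaoka--Yau inequality \cite{Lan15}, we remove the Higgs field by the inverse Cartier transform. As in \cite{Sun}, we compute $\ch_3$ from the Euler characteristics of Frobenius pull-backs. As in Reider's method \cite{Rei}, we study classes in $H^1$ through the instability of the associated extensions. The main new point is that these extensions enlarge a nef bundle to another \emph{nef} bundle of the same rank. Repeating this step makes the relevant $H^1$ negligible, while nefness controls the resulting change of $\ch_3$.

We follow the notation of \cite{Laz}.

\section{Asymptotic slopes}

We collect the facts on semistability that we need, and then pass to threefolds in positive characteristic. Let $Z$ be a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic $p>0$. The letter $q$ always denotes a power of $p$, and $G^{(q)}$ is the pull-back of a sheaf $G$ by the corresponding power of the absolute Frobenius. Define slopes by means of nef divisors $B_1,\ldots,B_{d-1}$ whose product is not numerically trivial.

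\begin{thm}[Langer {\cite[Thm.\ 2.7, Cor.\ 2.5, Thm.\ 3.2]{Lan04}}]\label{thm-Langer}
Let $G$ be a torsion-free sheaf of rank $\rho$ on $Z$.
\begin{enumerate}
\item For $q\gg0$, the Harder--Narasimhan factors of $G^{(q)}$ are strongly semistable. Their slopes, divided by $q$ and repeated according to rank, will be called the \emph{asymptotic slopes} $\mu_1\geq\ldots\geq\mu_\rho$ of $G$.
\item If $B$ is nef and $T_Z(B)$ is globally generated, then $\mu_1-\mu_{\max}(G)$ and $\mu_{\min}(G)-\mu_\rho$ lie between $0$ and $\frac{\rho-1}{p-1}B\cdot B_1\cdots B_{d-1}$.
\item If $d\geq2$ and $G$ is strongly semistable, then
\[
\big(c_1(G)^2-2\rho\ch_2(G)\big)\cdot B_2\cdots B_{d-1}\geq0.
\]
\end{enumerate}
\end{thm}

Let $d=3$ and let $L,P$ be nef with $L^2P>0$. The Hodge index theorem states that $(D^2P)(L^2P)\leq(DLP)^2$ for every divisor $D$. Applying this and (3) to the factors in (1), we get
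\begin{equation}
2\ch_2(G)\cdot P\leq\frac{\mu_1^2+\ldots+\mu_\rho^2}{L^2P},
\label{eq-Bogomolov}
\end{equation}
where slopes are taken with respect to $L\cdot P$. The same holds on surfaces, with $P$ omitted. Moreover, on a surface with a very ample divisor $H$, we have by \cite[Thm.\ 3.3]{Lan04b}
\begin{equation}
h^0(G)\leq\frac{\rho H^2}{2}\left(\frac{\mu_{\max,H}(G)}{H^2}+C_\rho\right)^2,
\label{eq-sections}
\end{equation}
with a constant $C_\rho$ that depends only on $\rho$.

Now let $E$ be a vector bundle of rank $r$ on a smooth projective variety of dimension $n\geq3$, such that $L=c_1(E)/r$ is ample. In terms of the $\mathbb{Q}$-twist $E\langle -L\rangle$, set
\[
\delta(E):=-\frac{\ch_2(E\langle -L\rangle)\cdot L^{n-2}}{L^n},\qquad
\gamma(E):=-\frac{\ch_3(E\langle -L\rangle)\cdot L^{n-3}}{L^n}.
\]
Since $E\langle -L\rangle$ has $c_1=0$, $c_2=-\ch_2$ and $c_3=2\ch_3$, we have
\begin{equation}
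\frac{c_2(E)\cdot L^{n-2}}{L^n}=\binom r2+\delta,\qquad
\frac{c_3(E)\cdot L^{n-3}}{L^n}=\binom r3+(r-2)\delta-2\gamma.
\label{eq-Chern}
\end{equation}
Our task is therefore to bound $\gamma$ from above in terms of $\delta$.

\begin{defn}
Let $r\geq4$, $\delta\geq0$ and $\eps>0$. An \emph{$\eps$-model} of $(r,\delta,\gamma)$ consists of
\begin{itemize}
\item a smooth projective threefold $Y$ over an algebraically closed field of positive characteristic, a very ample divisor $H$ and a smooth surface $S\in|H|$;
\item a divisor $L\equiv\ell H$, with $\ell\in\mathbb{Q}_{>0}$, which is twice an integral divisor;
\item a nef vector bundle $E$ of rank $r$ on $Y$ with $c_1(E)\equiv rL$, $\delta(E)=\delta$ and $\gamma(E)=\gamma$.
\end{itemize}
We require the asymptotic $L$-slopes of $E(-L)$ to be at least $-\eps L^3$, and those of $E(-L)|_S$ to be at least $-\eps L^2S$. The triple $(r,\delta,\gamma)$ is \emph{admissible} if it has an $\eps$-model for every $\eps>0$.
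\end{defn}

\begin{lem}\label{lem-reduction}
Let $(E,\varphi)$ be as in Theorem \ref{thm-Bogomolov}, but with any $n\geq3$ and $r\geq4$. Then $(r,t^2\delta(E),t^3\gamma(E))$ is admissible for $t=m/(m+1)$ and every integer $m\geq1$.
\end{lem}

\begin{proof}
Finite pull-back in characteristic zero preserves semistability of Higgs bundles, by Galois descent of the maximal destabilising subsheaf. After a Bloch--Gieseker cover \cite[Thm.\ 4.1.10]{Laz}, we may therefore assume that $\det E=\cO(2rmH_0)$ for an ample divisor $H_0$. Replace $E$ by $E(2H_0)$. Then $E$ is ample, $L=2(m+1)H_0$, and $\delta,\gamma$ have been multiplied by $t^2,t^3$.

By the restriction theorem for Higgs bundles \cite[Lem.\ 3.7]{Sim92}, successive general members of very ample multiples of $H_0$ cut out smooth varieties $Y\supseteq S\supseteq C$, of dimensions $3,2,1$, such that the Higgs bundle induced on $C$ is semistable. Spread out these data, and reduce them to the algebraic closure of a finite field of large characteristic $p$, in such a way that they lift to $W_2$. Ampleness and semistability are open conditions, so we may assume that they persist.

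Let $(V,\nabla)$ be the inverse Cartier transform of $(E,\varphi)|_Y$, see \cite{OV}. We use the following properties of this functor, for which we refer to \cite{OV, Lan15}. It is exact, it sends $(G,0)$ to $G^{(p)}$ with the canonical connection, it commutes with restriction to subvarieties that lift to $W_2$, and it sends semistable Higgs bundles to semistable flat bundles. Thus $V$ is an iterated extension of the bundles $(E^i|_Y)^{(p)}$. In particular, $V$ is nef, $c_1(V)=r\cdot pL$, and $V$ has the same invariants $\delta,\gamma$ as $E$.

No proper step of the Harder--Narasimhan filtration of $V|_C$ is preserved by $\nabla$. Hence consecutive slopes differ by at most $\deg K_C$. By Theorem \ref{thm-Langer}(2), the asymptotic slopes of $V(-pL)|_C$ are bounded independently of $p$. Given a rational $\eps>0$, it follows that $V\langle-(1-\eps)pL\rangle$ is ample on $C$ when $p$ is large. It is then also ample on a general deformation of $C$ as a complete intersection in $S$, or in $Y$. Such a curve avoids the singular locus of any given torsion-free quotient of $V^{(q)}|_S$, or of $V^{(q)}$. This gives the required slope bounds, so $V$ and $pL$ define an $\eps$-model.
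\end{proof}

\section{Nef modifications}

In this section we fix an admissible triple $(r,\delta,\gamma)$ and an $\eps$-model of it, and we put
\[
\sigma:=r/2,\qquad\tau:=\sigma-1.
\]
The constants in $O(\eps)$ may depend on $r$, $\delta$ and the real parameters in the statements below, but not on the model. We always take $\eps$ small in terms of the same data.

Let $\pi\colon Z\to Y$ be either the inclusion of $S$ or a birational morphism from a smooth projective threefold, and let $d=\dim Z$. A \emph{modification of level $q$} is a torsion-free sheaf $\cE$ of rank $r$ on $Z$ which contains $\pi^*E^{(q)}$. When working with it, \emph{we write $L$ for $q\pi^*L$, and we divide all intersection numbers and slopes by $L^d$}. Set $\deg D:=D\cdot L^{d-1}$ and
\[
\nu(\cE):=\deg c_1(\cE(-L))\geq0,\qquad
\beta(\cE):=\nu(\cE)^2-2\ch_2(\cE(-L))\cdot L^{d-2}.
\]
These numbers do not change under Frobenius pull-back, and $\beta(\pi^*E^{(q)})=2\delta$. Every quotient of $\cE$ is generically a quotient of $\pi^*E^{(q)}$. So the asymptotic slopes of $\cE(-L)$ are at least $-\eps$, and their sum is $\nu(\cE)$. As long as $\nu(\cE)$ is bounded, \eqref{eq-Bogomolov} gives
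\begin{equation}
\mu_{\max}(\cE(-L))\leq\nu(\cE)+O(\eps),\qquad\beta(\cE)\geq-O(\eps).
\label{eq-beta-positive}
\end{equation}
Suppose that $\cE'$ is a second modification with class $[\cE]+[M]-[M(-D)]$ in $K$-theory, where $M\equiv(t+1)L$ is a line bundle. Since $D^2L^{d-2}\leq(\deg D)^2$, we find
\begin{equation}
\nu(\cE')=\nu(\cE)+\deg D,\qquad
\beta(\cE')\leq\beta(\cE)-2\deg D\cdot\big(t-\nu(\cE')\big).
\label{eq-beta-step}
\end{equation}

\begin{lem}\label{lem-extension}
Fix $\lambda,t_{\max}>0$. Let $\cE$ be a locally free modification whose level is large in terms of $Z$, and let $\nu=\nu(\cE)$. Let $M\equiv(t+1)L$ be a line bundle, where
\[
\nu<t\leq t_{\max},\qquad 2\beta(\cE)\leq(t-\nu)^2-\lambda.
\]
Let $0\to\cE\to W\to M\to0$ be the extension defined by $u\in H^1(Z,\cE\otimes M^{-1})$. Then there is an effective divisor $D=D(u)$ with the following properties.
\begin{enumerate}
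\item The inclusion $M(-D)\subseteq M$ lifts to a saturated subsheaf of $W$, and $\deg D<(t-\nu)/2$.
\item If $D'$ is effective, $\nu+\deg D+\deg D'\leq t-1$, and $u$ maps to zero in $H^1(Z,\cE\otimes M^{-1}(D'))$, then $D\leq D'$.
\end{enumerate}
\end{lem}

\begin{proof}
The asymptotic slopes $\mu_i$ of $W(-L)$ are at least $-\eps$ and have sum $t+\nu$. By \eqref{eq-Bogomolov},
\[
\frac{(t+\nu)^2+\lambda}{2}\leq t^2+\nu^2-\beta(\cE)\leq\sum\mu_i^2\leq\mu_1(t+\nu)+O(\eps).
\]
Let $B\subseteq W$ be the maximal destabilising subsheaf. In our normalisation, the error term in Theorem \ref{thm-Langer}(2) tends to zero as the level grows. Hence $B(-L)$ has slope greater than $\frac{t+\nu}{2}+\frac{\lambda}{5t_{\max}}$. Its degree is at most $t+\nu+O(\eps)$, so it has rank one. Being saturated in $W$, it is a line bundle. By \eqref{eq-beta-positive}, $B$ is not contained in $\cE$. Thus it maps isomorphically onto some $M(-D)\subseteq M$, and (1) follows.

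The quotient $W/B$ is a modification with $\nu(W/B)=\nu+\deg D$. In the situation of (2), $M(-D')$ lifts to $W$. By \eqref{eq-beta-positive} its image in $W/B$ is zero. Hence $M(-D')\subseteq M(-D)$.
\end{proof}

We first apply this on the surface $S$. For $j\in\mathbb{Z}$, consider on $Y$ the bundle
\[
G_j:=\big(E(-\sigma L)\big)^{(q)}(-jH),\qquad t_j:=\tau+\frac{j}{q\ell}.
\]
Numerically, $G_j$ is the Frobenius pull-back of $E\langle-(t_j+1)L\rangle$.

\begin{lem}\label{lem-surface}
Let $\theta>r-1+\frac{\delta}{r-1}$ and $a>0$ satisfy $a\theta\geq\delta+a^2/2$. Put $g(t):=\min\{\delta,a(\theta-t)\}$. If $q\to\infty$ and $t_j\to t\in[0,\theta]$, then
\begin{equation}
\limsup\frac{h^3(Y,G_j)}{q^3\ell^3H^3}\leq\frac{rt^3}{6}-\delta t+\int_0^tg+O(\eps).
\label{eq-h3}
\end{equation}
Moreover,
\begin{equation}
\gamma\leq\int_0^\theta g=\delta\theta-\frac{\delta^2}{2a}.
\label{eq-weak}
\end{equation}
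\end{lem}

\begin{proof}
\emph{Step 1: if $q\gg0$ and $t_j\geq\theta$, then $H^1(S,G_j)=0$ and $H^1(Y,G_j)=0$.}
Take first the smallest such $j$, write $t=t_j$, and suppose that $0\neq u\in H^1(S,G_j)$. As $\theta^2>4\delta$, Lemma \ref{lem-extension} applies to $\cE=E^{(q)}|_S$. It gives a divisor $D\neq0$ with $\deg D<t/2$. On each component $\Gamma$ of $D$, the map $M(-D)|_\Gamma\to W|_\Gamma$ is non-zero and has image in $\cE|_\Gamma$. A line subsheaf of a nef bundle on a curve has degree at most that of the bundle. Therefore $((t+1)L-D)\cdot\Gamma\leq rL\cdot\Gamma$. Summing over the components with their multiplicities and using $D^2\leq(\deg D)^2$, we get $\deg D\geq t-r+1$. Now \eqref{eq-beta-positive} and \eqref{eq-beta-step}, applied to $W/M(-D)$, yield
\[
\delta+O(\eps)\geq\deg D\cdot(t-\deg D)\geq(t-r+1)(r-1).
\]
This contradicts the choice of $\theta$.

If $t_j\geq\theta$, then $t_j+1>r$, so $G_j$ has no sections on a smooth hyperplane section of $S$. Thus $H^1(S,G_{j+1})$ injects into $H^1(S,G_j)$, and all these groups vanish. Consequently $H^1(Y,G_{j+1})$ surjects onto $H^1(Y,G_j)$. Since $H^1(Y,G_j)=0$ for $j\gg0$, Step 1 follows.

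\emph{Step 2: the estimate on $S$.}
Let $f^i(j):=h^i(S,G_j)/(q^2\ell^2H^3)$. We write $\lesssim$ for inequalities that hold up to $O(\eps)+o(1)$ as $q\to\infty$, uniformly in $j$. We claim that
\begin{equation}
f^1(j)\lesssim g(t_j)\qquad\text{for }0\leq t_j\leq\theta.
\label{eq-h1}
\end{equation}
Put $G_j':=G_j^*|_S\otimes\omega_S$. Let $\rho_j$ be the rank of the subsheaf of $G'_j$ generated by its global sections. By \eqref{eq-sections} and Serre duality, $f^0(j)\lesssim0$ and $f^2(j)\lesssim\rho_jt_j^2/2$. Riemann--Roch gives
\begin{equation}
f^0(j)-f^1(j)+f^2(j)=rt_j^2/2-\delta+o(1).
\label{eq-RR-surface}
\end{equation}
Hence $f^1(j)\lesssim\delta$. If $\rho_j<r$, we even have $f^1(j)\lesssim\delta-t_j^2/2\leq a(\theta-t_j)$.

Let $j_0$ be the least index with $\rho_{j_0}=r$. Choose an injection $\cO_S^{\oplus r}\to G'_{j_0}$. Its cokernel $Q$ has dimension at most one. For $j\geq j_0-1$, the numbers $h^1(G'_j)$ and $h^1(Q((j-j_0)H))$ differ by an amount bounded independently of $q$ and $j$. The second one is a convex function of $j$. Indeed, a general pencil in $|H|$ maps the support of $Q$ finitely to $\mathbb{P}^1$, and $i\mapsto h^1(\cO_{\mathbb{P}^1}(i))$ is convex. Let $j_1$ be the least index with $j_1\geq j_0-1$ and $t_{j_1}\geq0$. If $t_{j_1}\geq\theta$, we are done. Otherwise, the bound $f^1(j)\lesssim a(\theta-t_j)$ holds at $j_1$, because either $\rho_{j_1}<r$ or $t_{j_1}=o(1)$. By Step 1, it also holds at the first index with $t_j\geq\theta$. Convexity gives it in between, which proves \eqref{eq-h1}.

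\emph{Step 3: conclusion.}
The restriction sequences give $h^3(Y,G_j)\leq\sum_{i<j}h^2(S,G_i)$. For $q\gg0$, the terms with $t_i<-2\eps$ vanish. Those with $-2\eps\leq t_i<0$ satisfy $f^2(i)\lesssim0$ by \eqref{eq-sections}. The others satisfy $f^2(i)\lesssim rt_i^2/2-\delta+g(t_i)$ by \eqref{eq-h1} and \eqref{eq-RR-surface}. Summation gives \eqref{eq-h3}. Finally,
\begin{equation}
\ch_3\big(E\langle-(t+1)L\rangle\big)=-\gamma+\delta t-rt^3/6.
\label{eq-ch3}
\end{equation}
For the first $j$ with $t_j\geq\theta$, we have $\chi(Y,G_j)\geq-h^3(Y,G_j)$ by Step 1. Riemann--Roch, \eqref{eq-h3} and \eqref{eq-ch3} give $\gamma\leq\int_0^\theta g+O(\eps)$. As $\eps$ is arbitrary, \eqref{eq-weak} follows.
\end{proof}

For small $\delta$, the bound \eqref{eq-weak} is roughly $\gamma\leq\frac{r-1}{2}\delta$, whereas we need $\gamma<\frac{r-2}{2}\delta$. To do better, we will use \eqref{eq-h3} at $t=\tau$, and remove the group $H^1$ by modifying $E$. For the rest of this section, assume that
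\begin{equation}
r\geq25,\qquad 0<\delta\leq0.016\,r^2=0.064\,\sigma^2.
\label{eq-range}
\end{equation}
In particular, $\sigma\geq12.5$ and $\tau\geq0.92\,\sigma$.

\begin{defn}
A \emph{chain} is a sequence $\pi^*E^{(q)}=E_0\subseteq E_1\subseteq\ldots\subseteq E_m$ of nef vector bundles of rank $r$ on a smooth projective birational model $\pi\colon Z\to Y$, such that
\[
E_i/E_{i-1}\cong\cO_{D_i}(\sigma L),\qquad \deg D_i\leq\tau-\nu(E_i),
\]
for effective divisors $D_1,\ldots,D_m$. We allow $m=0$. We put
\[
N:=\sum_{i=1}^mD_i,\qquad\nu:=\deg N,\qquad P_i:=\sigma L+D_1+\ldots+D_i,\qquad P:=P_m.
\]
\end{defn}

The pull-back of a chain by Frobenius, or to a higher smooth birational model, is a chain with the same normalised intersection numbers.

\begin{lem}\label{lem-chain}
For every chain, the divisors $P_i$ are nef, and
\begin{gather}
\beta(E_m)\leq2\delta-2\nu(\tau-\nu),\qquad 2\beta(E_m)\leq(\tau-\nu)^2-(\tau^2-4\delta),\label{eq-chain-beta}\\
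\nu\leq1.31\,\delta/\sigma\leq0.084\,\sigma.\label{eq-chain-nu}
\end{gather}
\end{lem}

\begin{proof}
Let $F_i$ be the kernel of the surjection $E_i|_{D_i}\to\cO_{D_i}(\sigma L)$. It is a vector bundle on $D_i$ and a quotient of $E_{i-1}|_{D_i}$, so it is nef. Its first Chern class is $P_i|_{D_i}$. Thus $P_i$ is non-negative on curves in $D_i$. On all other curves, $P_i=P_{i-1}+D_i$ is non-negative by induction.

Write $d_i=\deg D_i$ and $\nu_i=\nu(E_i)$. By \eqref{eq-beta-step}, $\beta(E_m)\leq2\delta-2\sum d_i(\tau-\nu_i)$. This implies both inequalities in \eqref{eq-chain-beta}, because $\nu_i\leq\nu$ and
\[
(\tau-\nu_{i-1})^2-(\tau-\nu_i)^2=2d_i(\tau-\nu_i)+d_i^2\leq4d_i(\tau-\nu_i).
\]
We have $\nu\leq\tau$ and $\tau^2-4\delta\geq0.5904\,\sigma^2$. By \eqref{eq-beta-positive}, the second inequality in \eqref{eq-chain-beta} gives $\tau-\nu\geq0.768\,\sigma$. The first one then gives $0.768\,\sigma\nu\leq\delta+O(\eps)$, whence \eqref{eq-chain-nu}.
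\end{proof}

The following estimate is the heart of the proof.

\begin{lem}\label{lem-key}
For every chain, $s:=\sum_{i=1}^mD_i^3\leq1.23\,\sigma\delta$.
\end{lem}

\begin{proof}
We prove two bounds for $s$, one for small and one for large $\nu$. First, $P_i^3-P_{i-1}^3-D_i^3=3D_iP_iP_{i-1}\geq0$. Together with the Khovanskii--Teissier inequality $P^3\leq(PL^2)^3$, this gives
\begin{equation}
s\leq P^3-\sigma^3\leq(\sigma+\nu)^3-\sigma^3.
\label{eq-first}
\end{equation}

For the second bound, we use that the Segre class $c_1^2-c_2=\frac12(c_1^2+2\ch_2)$ of the nef bundle $F_i$ has non-negative degree on $D_i$. This reads
\[
D_i\cdot\big(P_i^2+2\ch_2(E_i)-\sigma^2L^2\big)\geq0.
\]
Substitute $2\ch_2(E_i)=2\ch_2(E_m)-\sum_{j>i}(2\sigma LD_j-D_j^2)$ and sum over $i$. Using $2\sum_{i<j}D_iD_j=N^2-\sum D_j^2$, we obtain
\[
0\leq\sum_i\big(D_iP_i^2+D_i^2P_{i-1}\big)+2\ch_2(E_m)N-\sigma LN^2-\sigma^2L^2N.
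\]
We also have the identities
\begin{align*}
D_iP_i^2+D_i^2P_{i-1}&=\tfrac13(P_i^3-P_{i-1}^3)-\tfrac43D_i^3+2D_i^2P_i,\\
\tfrac13(P^3-P_0^3)&=\sigma^2L^2N+\sigma LN^2+\tfrac13N^3.
\end{align*}
Therefore
\begin{equation}
\tfrac43s\leq\tfrac13N^3+2\sum_iD_i^2P_i+2\ch_2(E_m)N.
\label{eq-Segre}
\end{equation}

We estimate the three terms in turn. Put $w:=NLP=\sigma\nu+N^2L$. Since $N$ is effective and $N^2L\leq\nu^2$, we have $0\leq w\leq\nu(\sigma+\nu)$. By the Hodge index theorem and $\nu\leq\sigma$,
\begin{equation}
N^3=N^2P-\sigma N^2L\leq\frac{w^2}{\sigma+\nu}-\sigma w+\sigma^2\nu\leq\sigma^2\nu.
\label{eq-term1}
\end{equation}
The numbers $D_iLP_i$ are non-negative. Their sum is $\sigma\nu+\frac12(N^2L+\sum D_i^2L)$, which is at most $\nu(\sigma+\nu)$. Hence
\begin{equation}
\sum_iD_i^2P_i\leq\sum_i\frac{(D_iLP_i)^2}{L^2P_i}\leq\frac{\nu^2(\sigma+\nu)^2}{\sigma}.
\label{eq-term2}
\end{equation}

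For the last term we apply \eqref{eq-Bogomolov} to $A:=E_m(-L)$, with respect to $L\cdot P$. Let $Q$ be a torsion-free quotient of rank $\rho$ of $E_m$, or of one of its Frobenius pull-backs. Then $c_1(Q)L^2\geq\rho(1-\eps)$. Moreover, $\det Q$ receives a map from a nef bundle which is surjective in codimension one, so $c_1(Q)LN\geq0$. The asymptotic $LP$-slopes of $A$ are thus at least $\sigma(1-\eps)-(\sigma+\nu)=-\nu-\sigma\eps$, and their sum is $w$. The sum of their squares is largest when all but one are minimal. As $r=2\sigma$, we get
\[
2\ch_2(A)P\leq\frac{(w+(r-1)\nu)^2+(r-1)\nu^2}{\sigma+\nu}+O(\eps)
\leq\frac{\nu^2(3\sigma+\nu)^2}{\sigma+\nu}+O(\eps).
\]
The last fraction is at most $9\sigma\nu^2$. By \eqref{eq-chain-beta}, $-2\ch_2(A)L\leq2\delta-2\tau\nu+\nu^2$. Consequently,
\begin{equation}
\begin{split}
2\ch_2(E_m)N&=2\ch_2(A)P-2\sigma\ch_2(A)L+2N^2L+r\nu\\
&\leq2\sigma\delta-2\sigma^2\nu+4\sigma\nu+(10\sigma+2)\nu^2+O(\eps).
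\end{split}
\label{eq-term3}
\end{equation}
Inserting \eqref{eq-term1}, \eqref{eq-term2} and \eqref{eq-term3} into \eqref{eq-Segre}, and using \eqref{eq-chain-nu}, we find
\begin{equation}
\begin{split}
\tfrac43s&\leq2\sigma\delta-\left(\tfrac53-\tfrac4\sigma\right)\sigma^2\nu
+\left(10+\tfrac2\sigma+2\left(1+\tfrac\nu\sigma\right)^2\right)\sigma\nu^2+O(\eps)\\
&\leq2\sigma\delta-1.34\,\sigma^2\nu+12.6\,\sigma\nu^2+O(\eps).
\end{split}
\label{eq-second}
\end{equation}

Write $\nu=y\delta/\sigma$, so that $0\leq y\leq1.31$. If $y\leq0.39$, then $\nu\leq0.025\,\sigma$, and \eqref{eq-first} gives $s\leq3.08\,\sigma^2\nu\leq1.21\,\sigma\delta$. If $y\geq0.39$, then \eqref{eq-second} and \eqref{eq-range} give
\[
\frac{s}{\sigma\delta}\leq\frac34\left(2-1.34\,y+0.81\,y^2\right)+O(\eps).
\]
The quadratic expression is convex, and it is less than $1.227$ at $y=0.39$ and at $y=1.31$. The lemma follows.
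\end{proof}

\begin{lem}\label{lem-existence}
For every $\eta>0$ there is a chain such that $G:=E_m(-\sigma L)$ satisfies
\[
\limsup_{q\to\infty}\frac{h^1(Z,G^{(q)})}{q^3L^3}\leq8r\eta.
\]
\end{lem}

\begin{proof}
We may assume $\eta\leq1$. By \eqref{eq-first} and \eqref{eq-chain-nu}, the number $P^3$ is bounded over all chains. Fix a chain for which it is within $\eta$ of the supremum. In this proof $L$ and $P$ refer to this chain, and we divide dimensions of cohomology groups, as well as intersection numbers, by $L^3$.

\emph{Step 1: every class prolongs the chain.}
Let $q\gg0$ and $u\in H^1(Z,G^{(q)})$. By \eqref{eq-chain-beta}, Lemma \ref{lem-extension} applies to $E_m^{(q)}$ with $M=\cO(q\sigma L)$, $t=\tau$ and $\lambda=\tau^2-4\delta$. Let $D=D(u)$. The zero scheme of $M(-D)\to W$ has codimension at least two. Principalise its ideal by a birational morphism $f\colon Z'\to Z$ from a smooth projective threefold \cite{CP}. Then the saturation of $f^*M(-D)$ in $f^*W$ is a subbundle. It has the form $(f^*M)(-D_{m+1})$, where $D_{m+1}$ is effective and $f^*D-D_{m+1}$ is exceptional. Let $E_{m+1}$ be the quotient bundle. It is nef, because $W$ is an extension of nef bundles. It contains $f^*E_m^{(q)}$ with quotient $f^*M|_{D_{m+1}}$. By Lemma \ref{lem-extension}(1), it prolongs the pull-back of our chain.

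It follows that $P':=f^*P+D_{m+1}/q$ is nef, that $\nu+DL^2/q\leq0.084\,\sigma$, and that
\[
DP^2/q\leq P'^3-P^3\leq\eta.
\]
Fix an ample divisor $B$ on $Z$ such that $B-P$ is nef, and $c>0$ such that $cL-B$ is pseudoeffective. Then $DB^2/q\leq P'B^2\leq c^2P'L^2\leq c^2r$. Hence, for a small rational number $\eta'>0$ independent of $q$ and $u$, the ample class $R:=P+\eta'B$ satisfies
\begin{equation}
D(u)\cdot R^2\leq2\eta q.
\label{eq-small}
\end{equation}

\emph{Step 2: one divisor kills all classes.}
Let $K(u)$ be the kernel of the map $H^1(G^{(q)})\to H^1(G^{(q)}(D(u)))$; it contains $u$. Choose $u$ such that $\dim K(u)$ is maximal, and let $v$ be any class. By the degree bound in Step 1, Lemma \ref{lem-extension}(2) shows that $D(u+xv)\leq D(u)+D(v)$ for every scalar $x$. So two distinct scalars $x,x'$ give the same divisor, and $K(u+xv)$ contains both $u$ and $v$. By Lemma \ref{lem-extension}(2) again, $D(u)\leq D(u+xv)$, so $K(u)\subseteq K(u+xv)$. Maximality implies $v\in K(u)$. Thus $K(u)=H^1(G^{(q)})$.

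\emph{Step 3: the size of the kernel.}
Let $0<D'\leq D(u)$. By the Hodge index theorem, \eqref{eq-small} and $R^3\geq\sigma^3$, we have $D'^2R\leq qD'R^2$. So some prime component $\Gamma$ of $D'$ satisfies $D'\Gamma R\leq q\Gamma R^2$. Fix $b$, independent of $q$, such that $bR$ is very ample. Let $C\subseteq\Gamma$ be the integral curve cut out by a general member of $|bR|$. Suppose that $G^{(q)}(D'-jbR)|_C$ has a non-zero section. Since $E_m$ is nef with $c_1(E_m)\equiv\sigma L+P$, we get
\[
jbR\cdot C\leq(qP+D')\cdot C\leq2qR\cdot C,
\]
that is, $j\leq2q/b$. Restricting successively to $C$ and to a hyperplane section of $C$, which has length $b^2\Gamma R^2$, we deduce that
\[
h^0\big(\Gamma,G^{(q)}(D')|_\Gamma\big)\leq r(2q+b)^2\cdot\Gamma R^2.
\]
This bounds the kernel of $H^1(G^{(q)}(D'-\Gamma))\to H^1(G^{(q)}(D'))$. Starting from $D'=D(u)$, remove one such component at a time. By Step 2 and \eqref{eq-small}, we obtain $h^1(G^{(q)})\leq2r\eta q(2q+b)^2$, as required.
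\end{proof}

\section{Proof of main results}

\begin{lem}\label{lem-near}
Let $(r,\delta,\gamma)$ be admissible, with $r\geq25$ and $\delta\leq0.016\,r^2$. Then $2\gamma\leq0.996\,(r-2)\delta$.
\end{lem}

\begin{proof}
If $\delta=0$, this follows from \eqref{eq-weak}. Let $\delta>0$, and put $\theta:=1.017\,r-1$ and $a:=1.01\,\delta/\theta$. The hypotheses of Lemma \ref{lem-surface} hold, since $\delta/(r-1)<0.017\,r$ and $\delta/\theta^2<0.017$. Moreover $\tau/\theta\geq0.47$, so that
\[
\int_0^\tau g\leq1.01\,\tau\delta\left(1-\frac{\tau}{2\theta}\right)\leq0.773\,\tau\delta.
\]

Take an $\eps$-model, and a chain as in Lemma \ref{lem-existence}. By \eqref{eq-ch3}, the bundle $G=E_m(-\sigma L)$ has
\[
\ch_3(G)=-\gamma+\delta\tau-\frac{r\tau^3}{6}+\frac s6.
\]
The sheaf $E_m/E_0$ has dimension at most two, so $h^3(G^{(q)})\leq h^3(E_0(-\sigma L)^{(q)})$. By Serre duality and $\pi_*\omega_Z\subseteq\omega_Y$, the latter is at most the corresponding number on $Y$, which is estimated by \eqref{eq-h3} with $j=0$ and $t=\tau$. Thus Riemann--Roch for $G^{(q)}$ and the inequality $\chi\geq-h^1-h^3$ give, as $q\to\infty$,
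\[
\gamma\leq\int_0^\tau g+\frac s6+8r\eta+O(\eps).
\]
By Lemma \ref{lem-key}, $s/6\leq0.205\,\sigma\delta\leq0.223\,\tau\delta$. Letting $\eta$ and then $\eps$ tend to zero, we obtain $\gamma\leq0.996\,\tau\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Bogomolov}]
By \eqref{eq-Chern}, we have to show that
\[
(r-2)\delta-2\gamma\geq0.004\,(r-2)\delta.
\]
If $\delta\leq0.016\,r^2$, this follows from Lemmas \ref{lem-reduction} and \ref{lem-near}, on letting $m\to\infty$.

Suppose that $\delta>0.016\,r^2$. For a partition $\alpha$ of $n$, let $\chi^\alpha$ be the corresponding irreducible character of the symmetric group. Let $s_\alpha(E)$ be the corresponding Schur polynomial in the Chern roots of $E$. Frobenius' formula gives
\[
c_1(E)^n=\sum_\alpha\chi^\alpha(1)\,s_\alpha(E),\qquad
6\ch_3(E)\cdot c_1(E)^{n-3}=\sum_\alpha\chi^\alpha\big((123)\big)\,s_\alpha(E).
\]
The sum of transpositions $\sum_{i<n}(i\,n)$ is self-adjoint in every unitary representation. Its square is the sum of $n-1$ copies of the identity and of $(n-1)(n-2)$ three-cycles. Taking traces, we see that $\chi^\alpha((123))\geq-\chi^\alpha(1)/(n-2)$. Since $E$ is nef, $s_\alpha(E)\geq0$ by \cite{FL, DPS}. Therefore
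\[
r-6\delta-6\gamma=\frac{6\ch_3(E)\cdot L^{n-3}}{L^n}\geq-\frac{r^3}{n-2}\geq-\frac{r^3}{22}.
\]
Using $\delta>0.016\,r^2$ and $r\geq25$, we conclude that
\[
(r-2)\delta-2\gamma\geq r\delta-\frac r3-\frac{r^3}{66}\geq(1-0.034-0.947)\,r\delta\geq0.004\,(r-2)\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
As $\Omega_X$ is nef, $X$ contains no rational curves. Hence the big and nef divisor $K_X$ is ample \cite{Kaw}. Consider Simpson's system of Hodge bundles $E=\Omega_X\oplus\cO_X$, whose Higgs field is the identity map $\Omega_X\to\cO_X\otimes\Omega_X$. It is stable with respect to $K_X$, see \cite{Sim88} and \cite[Section 7]{GKPT}. It is nef of rank $n+1\geq25$ and has the Chern classes of $\Omega_X$. Theorem \ref{thm-Bogomolov} gives the inequality. It also shows that equality forces \eqref{eq-proportionality} for $k=2$, so that $X$ is a ball quotient by Yau's theorem. The converse is \eqref{eq-proportionality} for $k=3$.
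\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-all-dimensions}]
By Theorem \ref{thm-main}, we may assume that $r=n+1\leq24$. Let $E=\Omega_X\oplus\cO_X$ as above, and put $c:=c_3(E)L^{n-3}/L^n$. We must show that $c\geq r^3/1600$. The Segre class $c_1^3-2c_1c_2+c_3$ of $E$ is non-negative, so \eqref{eq-Chern} gives
\begin{equation}
c\geq2r\delta-r^2.
\label{eq-Schur}
\end{equation}
By Lemma \ref{lem-reduction} and passage to the limit, \eqref{eq-weak} holds for the invariants of $E$. If $\delta=0$, it gives $\gamma\leq0$ and we are done. So let $\delta>0$.

Suppose that $r=4$. If $\delta\geq2.005$, then \eqref{eq-Schur} gives $c\geq0.04=r^3/1600$. Otherwise, take $\theta=3.67$ and $a=0.297\,\delta$ in \eqref{eq-weak}. This is allowed, since $3+\delta/3<3.67$ and $a\theta>1.089\,\delta>\delta+a^2/2$. We get $\gamma\leq1.987\,\delta$. Hence
\[
c=4+2\delta-2\gamma\geq4-1.974\cdot2.005>0.04.
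\]

Suppose that $5\leq r\leq24$. If $\delta\geq3r/5$, then \eqref{eq-Schur} gives $c\geq r^2/5\geq r^3/120$. Otherwise, take $\theta=r$ and $a=4\delta/(3r)$ in \eqref{eq-weak}. We get $\gamma\leq5r\delta/8$, and therefore
\[
\frac{c}{r^3}\geq\frac{1}{r^3}\left(\binom r3-\frac{3r}{5}\Big(2+\frac r4\Big)\right)
=\frac16-\frac{13}{20r}-\frac{13}{15r^2}\geq\frac1{500}.\qedhere
\]
\end{proof}

\begin{thebibliography}{GKPT19}

\bibitem[BMT14]{BMT} A.~Bayer, E.~Macr\`i and Y.~Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. \textbf{23} (2014), 117--163.

\bibitem[CF26]{CF} Y.~Cheng and S.~Feyzbakhsh, \emph{Stability conditions on threefolds}, preprint, arXiv:2607.04788.

\bibitem[CP08]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I}, J. Algebra \textbf{320} (2008), 1051--1082.

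\bibitem[DPS94]{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994), 295--345.

\bibitem[FL83]{FL} W.~Fulton and R.~Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. \textbf{118} (1983), 35--60.

\bibitem[GKPT19]{GKPT} D.~Greb, S.~Kebekus, T.~Peternell and B.~Taji, \emph{The Miyaoka--Yau inequality and uniformisation of canonical models}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 1487--1535.

\bibitem[Kaw91]{Kaw} Y.~Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. \textbf{105} (1991), 609--611.

\bibitem[Lan04a]{Lan04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem[Lan04b]{Lan04b} A.~Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. \textbf{124} (2004), 571--586.

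\bibitem[Lan15]{Lan15} A.~Langer, \emph{Bogomolov's inequality for Higgs sheaves in positive characteristic}, Invent. Math. \textbf{199} (2015), 889--920.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, Berlin, 2004.

\bibitem[LLPZ26]{LLPZ} C.~Li, Z.~Liu, A.~Perry and X.~Zhao, \emph{Generalized Bogomolov--Gieseker inequalities via Frobenius}, preprint, arXiv:2610.18595.

\bibitem[LZ22]{LZ} P.~Li and F.~Zheng, \emph{Chern class inequalities on polarized manifolds and nef vector bundles}, Int. Math. Res. Not. (2022), no.~8, 6262--6288.

\bibitem[Miy77]{Miy} Y.~Miyaoka, \emph{On the Chern numbers of surfaces of general type}, Invent. Math. \textbf{42} (1977), 225--237.

\bibitem[M\"ul26]{Mul} N.~M\"uller, \emph{Characterising ball quotients through their (higher) Chern numbers}, preprint, arXiv:2602.05509.

\bibitem[OV07]{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{106} (2007), 1--138.

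\bibitem[Rei88]{Rei} I.~Reider, \emph{Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.

\bibitem[Sim88]{Sim88} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988), 867--918.

\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{75} (1992), 5--95.

\bibitem[Sun25]{Sun} H.~M.~Sun, \emph{Bogomolov type inequalities and Frobenius semipositivity}, preprint, arXiv:2504.16829.

\bibitem[Yau77]{Yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977), 1798--1799.

\end{thebibliography}

\end{document}
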